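\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\TV}{d_{\mathrm{TV}}}
\DeclareMathOperator{\erf}{erf}

\begin{document}
\allowdisplaybreaks

\title{\textbf{Spectral gap and cutoff profile for the Langevin dynamics of gradient interface models}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how fast the Langevin dynamics of a uniformly convex gradient interface model relaxes on a discrete torus of side $N$ in dimension $d\ge2$. The heights may be scalar or vector-valued, and the potential need not be close to a quadratic one. The spectral gap equals $N^{-2}(\bar\lambda+O(N^{-\alpha}))$, where $\bar\lambda$ is the first eigenvalue of the elliptic operator defined by the Hessian of the surface tension. From initial heights of order $N$, total-variation cutoff occurs at time $\frac{d}{2\bar\lambda}N^2\log N$, and the profile in the window of width $N^2$ is an explicit error function. We also identify the non-equilibrium fluctuations around the mean in every dimension. All three results follow from the homogenization, in operator norm, of the parabolic system obtained by linearizing the dynamics. The operator norm is reached through a weak-norm estimate, which needs moment bounds only for deterministic pairings.
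\end{abstract}

\tableofcontents

\section{Introduction}

\noindent
We are concerned with the approach to equilibrium of the stochastic system
\begin{equation}\label{micro}
 d\phi_\tau(x)=-\nabla^*DW(\nabla\phi_\tau)(x)\,d\tau+\sqrt2\,d\beta_\tau(x),
 \qquad x\in(\Z/N\Z)^d,\quad d\ge2 .
\end{equation}
Here $\nabla$ is the discrete gradient, the $\beta(x)$ are independent Brownian motions, and the heights $\phi(x)\in\R^m$ are taken modulo a common additive constant. The potential $W$ is uniformly convex. The standard Ginzburg--Landau $\nabla\phi$ model is the case $m=1$, $W(\xi)=\sum_iV(\xi_i)$; see \cite{Funaki}. Our goal is to find the leading constant of the spectral gap, the mixing time up to an error $o(N^2)$, and the fluctuations on the way to equilibrium.

In the scalar case, Funaki and Spohn \cite{FS} proved that \eqref{micro} has a hydrodynamic limit on the time scale $N^2$, governed by the surface tension $\sigma$. Equilibrium fluctuations were identified by Naddaf and Spencer \cite{NS} and by Giacomin, Olla, and Spohn \cite{GOS}. Armstrong and Wu \cite{AW} showed that $\sigma\in C^{2,\beta}$ and that its Hessian is the matrix appearing in these fluctuations. Armstrong and Dario \cite{AD} gave a rate for the hydrodynamic limit and interpreted the last identity as the commutation of homogenization and linearization, in the sense of \cite{AFK}.

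Sharp mixing results for such interfaces have relied on exact eigenfunctions of the generator, in the tradition of Wilson \cite{Wilson}. For the heat-bath dynamics, Caputo, Labb\'e, and Lacoin \cite{CLL} computed the gap and proved cutoff for convex potentials in dimension one, and Ganguly and Gheissari \cite{GG} proved cutoff for the Gaussian field in dimension two. No such eigenfunction is available for \eqref{micro} when $W$ is not quadratic. Salez \cite{Salez} showed that a non-negatively curved diffusion has cutoff whenever the product of its gap and its mixing time diverges. That criterion covers \eqref{micro}, but it does not locate the transition. The classical convexity bounds determine the gap only up to the ellipticity ratio of $W$. To our knowledge, the constant in the gap, the position of the cutoff, and the profile have remained open for non-quadratic potentials in $d\ge2$.

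Away from equilibrium, fluctuations were obtained by Chang and Yau \cite{CY} for the one-dimensional Ginzburg--Landau model. Results for particle systems in dimensions $d\le3$ are due to Jara and Menezes \cite{JM} and Landim and Sethuraman \cite{LS}. For \eqref{micro} with $d\ge2$, whose invariant measures have long-range correlations, the limit theorem of \cite{GOS} concerns the stationary dynamics only.

The main obstacle is one of precision. At the mixing time the memory of the initial condition has relative size $N^{-d/2}$, which is smaller than the known errors in the hydrodynamic limit. One must therefore follow the difference of two coupled trajectories, with a small \emph{relative} error, over about $\log N$ macroscopic time units. This difference solves a linear parabolic system with time-dependent random coefficients, and it is correlated with those coefficients. Homogenization for each fixed initial datum is thus insufficient.

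A similar obstacle appears in the work of Pan, Wang, and Xu \cite{PWX} on fundamental solutions of random parabolic systems. Their weak-norm estimate \cite[Lemma 1.4]{PWX}, which develops an elliptic lemma of Bella, Giunti, and Otto \cite{BGO}, bounds moments of a solution by moments of its pairings with deterministic test functions. The mechanism is that solutions form a compact family, so that the supremum over test functions can be replaced by a spectral sum before the expectation is taken. We apply this idea to the whole solution operator of the linearized dynamics.

Section \ref{sec:2} collects estimates that are uniform in the mesh size. Section \ref{sec:3} contains the weak-norm estimate and a quantitative hydrodynamic limit. Theorems \ref{thm:prop} and \ref{thm:fluct} are proved in Section \ref{sec:4}, and Theorems \ref{thm:gap} and \ref{thm:cutoff} in Section \ref{sec:5}.

\subsection{Assumptions and main results}

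\noindent
Let $m\ge1$, and let $W\in C^2(\R^{m\times d})$ satisfy
\begin{equation}\label{c:1}
 \lambda\le D^2W(\xi)\le\Lambda,\qquad
 |D^2W(\xi)-D^2W(\xi')|\le\mathsf M|\xi-\xi'|^\gamma
\end{equation}
for all $\xi,\xi'$, where $0<\lambda\le\Lambda$ and $\gamma\in(0,1]$. No symmetry is required, so a tilt $\xi$ can be included by replacing $W$ with $W(\xi+\cdot)$. Subtracting a linear function does not change \eqref{micro}, and we assume $DW(0)=0$.

We work in macroscopic variables. Put $\ep=1/N$ with $N\ge2$, and $\delta=\ep^{d/2}$. Let $H$ be the space of mean-zero functions in $L^2(\T^d;\R^m)$, with scalar product $(\cdot,\cdot)$ and norm $\|\cdot\|$. Let $H_\ep\subset H$ consist of the functions that are constant on the cubes of the mesh $\ep\Z^d$, and let $\Pi_\ep$ be the orthogonal projection onto $H_\ep$. Set $\nabla_{\ep,i}f=\ep^{-1}(f(\cdot+\ep e_i)-f)$, and let $B$ be a two-sided cylindrical Wiener process on $H$. The mean-zero part of $\ep\phi_{t/\ep^2}(x/\ep)$ then has the law of the solution of
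\begin{equation}\label{sde}
 du_\ep=-\nabla_\ep^*DW(\nabla_\ep u_\ep)\,dt+\sqrt2\,\delta\,\Pi_\ep dB
 \qquad\text{in }H_\ep .
\end{equation}
We write $\mathcal P_t$ for its transition kernel and $\langle\cdot\rangle$ for expectation. For $\xi\in\R^{m\times d}$, define a probability measure on $H_\ep$ and a finite-volume surface tension by
\[
 \mu_\ep^\xi(du)=\frac1{Z_\ep(\xi)}\exp\Big\{-\ep^{-d}\int_{\T^d}W(\xi+\nabla_\ep u)\Big\}du,
 \qquad
 \sigma_\ep(\xi)=-\ep^d\log\frac{Z_\ep(\xi)}{Z_\ep(0)} .
\]
The dynamics \eqref{sde} is reversible with respect to $\mu_\ep:=\mu_\ep^0$. The limit $\sigma=\lim_{\ep\to0}\sigma_\ep$ exists and again satisfies \eqref{c:1}, with other H\"older constants (Lemma \ref{lem:sigma}). For $h\in H$, let $\bar u$ be the energy solution of the hydrodynamic equation
\begin{equation}\label{hydro}
 \partial_t\bar u=\nabla\cdot D\sigma(\nabla\bar u),\qquad\bar u(0)=h .
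\end{equation}
Let $\mathcal L_0=-\nabla\cdot D^2\sigma(0)\nabla$ on $H$. Its lowest eigenvalue is
\[
 \bar\lambda=4\pi^2\min\big\{(b\otimes k)\cdot D^2\sigma(0)(b\otimes k):\ k\in\Z^d\setminus\{0\},\ b\in\R^m,\ |b|=1\big\},
\]
and we denote the corresponding eigenspace by $\mathcal E$.

We allow the value $\ep=0$, with $H_0=H$, $\nabla_0=\nabla$ and $\Pi_0=\mathrm{Id}$. A coefficient $a(t,x)$ is \emph{admissible} if it is a measurable field of symmetric linear maps of $\R^{m\times d}$ with $\lambda\le a\le\Lambda$, constant in $x$ on the cubes of the mesh when $\ep>0$. Its \emph{propagator} $U_a(t,s):H\to H$ maps $f$ to $v(t)$, where
\[
 \partial_tv+\nabla_\ep^*a\nabla_\ep v=0,\qquad v(s)=\Pi_\ep f .
\]
We write $U_\ep$ for the propagator of $D^2W(\nabla_\ep u_\ep)$, and $\bar U$ for that of $D^2\sigma(\nabla\bar u)$. Applied to operators, $\|\cdot\|$ is the operator norm on $H$. Below, $\alpha>0$ and the implicit constants depend only on $d,m,\lambda,\Lambda,\gamma,\mathsf M$ and on any indicated subscripts.

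\begin{theorem}[Homogenization of the propagator]\label{thm:prop}
Let $T\ge1$ and $h\in H\cap H^1$. Let $u_\ep$ solve \eqref{sde} with a possibly random initial value, and set $\rho=\ep+\langle\|u_\ep(0)-h\|^2\rangle^{1/2}$. Then
\begin{equation}\label{pri:prop}
 \big\langle\|U_\ep(t,s)-\bar U(t,s)\|^2\big\rangle^{1/2}
 \lesssim_{T,\|\nabla h\|}\frac{\rho^\alpha}{t-s}
 \qquad\text{for }0\le s<t\le T .
\end{equation}
If instead $u_\ep(0)=h_\ep$ is deterministic and converges weakly to some $h\in H$, then
\begin{equation}\label{pri:weak}
 \big\langle\|u_\ep(s)-\bar u(s)\|^2+\|U_\ep(t,s)-\bar U(t,s)\|^2\big\rangle\to0
 \qquad\text{for }0<s<t .
\end{equation}
\end{theorem}

The next two theorems are our main results.

\begin{theorem}[Spectral gap]\label{thm:gap}
Let $\mathrm{gap}_\ep$ be the spectral gap of \eqref{sde} in $L^2(\mu_\ep)$. For all sufficiently small $\ep$,
\[
 |\mathrm{gap}_\ep-\bar\lambda|\lesssim\ep^\alpha .
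\]
\end{theorem}

\begin{theorem}[Cutoff profile]\label{thm:cutoff}
For every $h\in H$, the limit $\mathcal A(h)=\lim_{t\to\infty}e^{\bar\lambda t}\bar u(t)$ exists in $H$ and belongs to $\mathcal E$. Put
\[
 t_\ep=\frac{d}{2\bar\lambda}\log\frac1\ep .
\]
If $h_\ep\in H_\ep$ converges weakly to $h$, then for every $s\in\R$,
\begin{equation}\label{pri:profile}
 \lim_{\ep\to0}\TV\big(\mathcal P_{t_\ep+s}(h_\ep,\cdot),\mu_\ep\big)
 =\erf\Big(\sqrt{\bar\lambda/8}\;\|\mathcal A(h)\|\,e^{-\bar\lambda s}\Big).
\end{equation}
Moreover, for every $R>0$ the number $A_R=\sup_{\|h\|\le R}\|\mathcal A(h)\|$ is positive and finite, and
\begin{equation}\label{pri:worst}
 \lim_{\ep\to0}\ \sup_{h\in H_\ep,\ \|h\|\le R}\TV\big(\mathcal P_{t_\ep+s}(h,\cdot),\mu_\ep\big)
 =\erf\Big(\sqrt{\bar\lambda/8}\;A_R\,e^{-\bar\lambda s}\Big).
\end{equation}
\end{theorem}

In the original variables, the gap of \eqref{micro} is $N^{-2}(\bar\lambda+O(N^{-\alpha}))$. By \eqref{pri:worst}, the time needed to come within distance $\eta\in(0,1)$ of equilibrium, from every interface of root mean square height at most $RN$, is
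\[
 \frac{N^2}{\bar\lambda}\bigg(\frac d2\log N+\log\frac{\sqrt{\bar\lambda/8}\,A_R}{\erf^{-1}(\eta)}+o(1)\bigg).
\]
Some bound on the initial heights is necessary, since the state space is unbounded. For the scalar model with $V$ even, $D^2\sigma(0)=\mathsf a\,\mathrm{Id}$ and the leading term is $\frac{d}{8\pi^2\mathsf a}N^2\log N$.

\begin{theorem}[Non-equilibrium fluctuations]\label{thm:fluct}
Let $u_\ep(0)=h_\ep$ be deterministic and converge weakly to $h\in H$. Set $X_\ep=\delta^{-1}(u_\ep-\langle u_\ep\rangle)$. Let $X$ be the solution of
\[
 dX=\nabla\cdot\big(D^2\sigma(\nabla\bar u)\nabla X\big)\,dt+\sqrt2\,dB,\qquad X(0)=0,
\]
that is, $(X(t),g)=\sqrt2\int_0^t(\bar U(t,r)^*g,dB_r)$ for $g\in H$. Then $X_\ep\to X$ in probability in $C([0,T];H^{-\nu})$ for all $T<\infty$ and $\nu>1+d/2$. If $h\in H^1$ and $h_\ep=\Pi_\ep h$, then also
\[
 \sup_{t\le T}\big\langle|(X_\ep(t)-X(t),g)|^2\big\rangle\lesssim_{T,\|\nabla h\|}\ep^\alpha\|g\|^2 .
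\]
\end{theorem}

The field in Theorem \ref{thm:fluct} is centered at its mean, and we make no claim that $\langle u_\ep\rangle-\bar u$ is $o(\delta)$. We do not treat Dirichlet boundary conditions or the heat-bath dynamics, and the exponent $\alpha$ is not optimized.

\subsection{Proof strategy and main ingredients}

\paragraph{Weak-norm estimates.}
Let $P_K$ be the projection of $H$ onto the Fourier modes with $|k|\le K$. The following lemma is our operator version of \cite[Lemma 1.4]{PWX}. On its right-hand side the supremum stands outside the expectation.

\begin{lemma}[Weak-norm estimate for propagators]\label{lem:weak}
There is $\theta=\theta(d,m,\lambda,\Lambda)\in(0,1)$ with the following property. Let $a$ and $b$ be random admissible coefficients, for the meshes $\ep$ and $0$ respectively. Let $0<t-s\le T$ and $\mathcal D=U_a(t,s)-U_b(t,s)$. Then, for $1\le K\le1/\ep$,
\[
 \big\langle\|\mathcal D\|^2\big\rangle^{1/2}\lesssim_T
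 K^d\sup_{\substack{f,g\in P_KH\\ \|f\|=\|g\|=1}}\big\langle|(g,\mathcal Df)|^2\big\rangle^{1/2}
 +\frac{K^{-\theta}}{t-s}.
\]
\end{lemma}

\paragraph{Deterministic pairings.}
The propagators $U_\ep$ and $\bar U$ are the derivatives of the flows of \eqref{sde} and \eqref{hydro} with respect to the initial datum. A Meyers estimate shows that these derivatives are H\"older continuous, uniformly in $\ep$. A rate of convergence for the flows therefore gives a rate for each pairing, by a difference quotient. In this way we obtain the commutation of homogenization and linearization studied in \cite{AFK,AD}, without a two-scale expansion of the linearized equation.

\paragraph{Gap, profile, and fluctuations.}
The gradient of an eigenfunction is transported by the adjoint propagator, as in the Helffer--Sj\"ostrand representation used in \cite{NS,GOS}. Together with hypercontractivity, this gives the lower bound on the gap. For the profile, we iterate \eqref{pri:prop} up to time $t_\ep$ and find that the trajectory differs from a stationary one by $\delta$ times a deterministic element of $\mathcal E$. We then compare its law with an exponential tilt of $\mu_\ep$, a device used by Lacoin \cite{Lacoin} for the exclusion process. The fluctuations are read off from the Clark--Ocone formula.

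\subsection{Notation}

\noindent
The symbol $\lesssim$ means $\le$ up to a constant that does not depend on $\ep$, and $\alpha$ may decrease from line to line. We write $Q_t=(0,t)\times\T^d$. The filtration of $B$ is $(\mathcal F_r)$, and $\langle\,\cdot\mid\mathcal F_r\rangle$ is conditional expectation. For a function $F$ on $H_\ep$, $DF$ is its gradient with respect to $(\cdot,\cdot)$. Total variation is normalized to take values in $[0,1]$. Finally, $c_0=16\lambda$.

\section{Estimates uniform in the mesh}\label{sec:2}

\noindent
We have $\|\nabla_\ep v\|^2\ge16\|v\|^2$ on $H_\ep$ for every $\ep\ge0$. The energy estimate therefore gives
\begin{equation}\label{energy}
 \|U_a(t,s)\|\le e^{-c_0(t-s)},\qquad
 2\lambda\int_s^t\|\nabla_\ep U_a(r,s)f\|^2\,dr\le\|f\|^2 .
\end{equation}
Since $a$ is symmetric, $U_a(t,s)^*$ is the propagator of the time-reversed coefficient. All estimates for propagators thus hold for their adjoints.

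Let $S_\ep$ denote averaging over translations by $[0,\ep]^d$, and let $S_\ep^i$ be the same average with the $i$th direction omitted. For $v\in H_\ep$,
\begin{equation}\label{smooth}
 \|v-S_\ep v\|\lesssim\ep\|\nabla_\ep v\|,\qquad \partial_iS_\ep v=S_\ep^i\nabla_{\ep,i}v .
\end{equation}
It follows that
\begin{equation}\label{high}
 \|(1-P_K)v\|\lesssim K^{-1}\|\nabla_\ep v\|\qquad\text{for }1\le K\le1/\ep,
\end{equation}
and this also holds for $\ep=0$ and all $K\ge1$.

\begin{lemma}[Meyers estimate]\label{lem:meyers}
There is $p=p(d,m,\lambda,\Lambda)>2$ with the following property. Let $\ep\ge0$ and $0<\tau\le T$, and let $a$ be admissible. Let $v(t)\in H_\ep$ be an energy solution of $\partial_tv+\nabla_\ep^*a\nabla_\ep v=\nabla_\ep^*F$ on $(0,\tau)$, where $F$ is constant on the cubes of the mesh. Then
\[
 \|\nabla_\ep v\|_{L^p((\tau/2,\tau)\times\T^d)}\lesssim_T\tau^{-1}\big(\|v(0)\|+\|F\|_{L^p(Q_\tau)}\big).
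\]
\end{lemma}

\begin{proof}
We follow the perturbation argument of Meyers \cite{Meyers}. Let $\mathcal T$ map $F$ to $\Lambda\nabla_\ep w$, where $\partial_tw+\Lambda\nabla_\ep^*\nabla_\ep w=\nabla_\ep^*F$ and $w(0)=0$. Its norm on $L^2$ is at most $1$. Its norm on $L^4$ is bounded uniformly in $\ep$ and $\tau$. This is the Calder\'on--Zygmund estimate for the heat equation, which on the lattice follows from the Marcinkiewicz multiplier theorem and de Leeuw's transference theorem \cite{Grafakos}. By interpolation we can fix $p>2$ such that
\[
 (1-\lambda/\Lambda)\|\mathcal T\|_{L^p\to L^p}\le1-\lambda/(2\Lambda),\qquad \tfrac12-\tfrac1p<\tfrac1d .
\]
If $v(0)=0$, then $\Lambda\nabla_\ep v=\mathcal T((\Lambda-a)\nabla_\ep v+F)$. The Neumann series converges in both $L^2$ and $L^p$, so $\|\nabla_\ep v\|_{L^p(Q_\tau)}\lesssim\|F\|_{L^p(Q_\tau)}$.

In general, write $v=\nabla_\ep^*G$ with $G=\nabla_\ep(\nabla_\ep^*\nabla_\ep)^{-1}v$. The Hausdorff--Young inequality, the condition $\frac12-\frac1p<\frac1d$, and the energy estimate give
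\[
 \|G(t)\|_{L^p}\lesssim\|v(t)\|\lesssim\|v(0)\|+\|F\|_{L^2(Q_\tau)} .
\]
Choose $\eta(t)\in[0,1]$ with $\eta(0)=0$, $\eta=1$ on $(\tau/2,\tau)$ and $|\eta'|\le2/\tau$. The first case applies to $\eta v$, with the source $\eta F+\eta'G$.
\end{proof}

From now on, $\theta=1-2/p$.

\begin{lemma}[Compactness and stability]\label{lem:compact}
Let $a$ and $b$ be admissible for the same mesh $\ep\ge0$, and let $0<\tau=t-s\le T$. Then, for $K\ge1$ with $K\ep\le1$,
\begin{align}
 \|(1-P_K)U_a(t,s)\|+\|U_a(t,s)(1-P_K)\|&\lesssim_T\tau^{-1}K^{-\theta},\label{compact}\\
 \|U_a(t,s)-U_b(t,s)\|&\lesssim_T\tau^{-1}\|a-b\|_{L^2((s,t)\times\T^d)}^{\theta}.\label{stable}
\end{align}
\end{lemma}

\begin{proof}
Let $\|f\|=\|g\|=1$ and $v(r)=U_a(r,s)f$.

\textbf{Step 1.} Arguments for \eqref{compact}. By duality it suffices to bound the first term. We may assume $K^{-2}\le\tau/2$, since otherwise \eqref{energy} gives the claim. Put $v^\perp=(1-P_K)v$. As $P_K$ commutes with $\nabla_\ep$ on $L^2(\T^d)$, we have $\frac{d}{dr}\|v^\perp\|^2\le2\Lambda\|\nabla_\ep v\|^2$. Integrate from $r$ to $t$ and average over $r\in I=(t-K^{-2},t)$. By \eqref{high}, H\"older's inequality and Lemma \ref{lem:meyers},
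\[
 \|v^\perp(t)\|^2\le K^2\int_I\|v^\perp\|^2+2\Lambda\int_I\|\nabla_\ep v\|^2
 \lesssim\int_I\|\nabla_\ep v\|^2\lesssim K^{-2\theta}\tau^{-2}.
\]

\textbf{Step 2.} Arguments for \eqref{stable}. Let $w(r)=U_b(t,r)^*g$. Differentiating $(w(r),v(r))$ yields
\[
 \big(g,(U_a(t,s)-U_b(t,s))f\big)=\int_s^t\big((b-a)\nabla_\ep v,\nabla_\ep w\big)\,dr .
\]
On the later half of $(s,t)$, bound $\nabla_\ep v$ in $L^p$ by Lemma \ref{lem:meyers} and $\nabla_\ep w$ in $L^2$ by \eqref{energy}. On the earlier half, exchange their roles. The remaining factor is $\|a-b\|_{L^{2/\theta}}\lesssim\|a-b\|_{L^2}^\theta$.
\end{proof}

Let $u$ and $u'$ solve \eqref{sde} with the same noise. Then
\begin{equation}\label{diff}
 u'(t)-u(t)=U_b(t,s)\big(u'(s)-u(s)\big),\qquad
 b=\int_0^1D^2W\big(\nabla_\ep u+r\nabla_\ep(u'-u)\big)\,dr .
\end{equation}
In particular the flow is a pathwise contraction with rate $c_0$. The same holds with $W(\xi+\cdot)$ in place of $W$. For that potential, the solutions started from $0$ at time $-n$ therefore converge as $n\to\infty$ to an adapted stationary solution $\varphi^\xi$, which has law $\mu_\ep^\xi$ at each time. We write $\varphi=\varphi^0$.

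The drift in \eqref{sde} is $C^1$ with bounded derivative. For a deterministic initial value, the Malliavin derivative of $(u_\ep(t),g)$ at time $r<t$ is thus $\sqrt2\,\delta\,U_\ep(t,r)^*g$. The Clark--Ocone formula \cite{Nualart} reads
\begin{equation}\label{CO}
 \big(u_\ep(t)-\langle u_\ep(t)\rangle,g\big)
 =\sqrt2\,\delta\int_0^t\Big(\big\langle U_\ep(t,r)^*g\mid\mathcal F_r\big\rangle,dB_r\Big).
\end{equation}
By \eqref{energy} and dominated convergence it also holds for $\varphi^\xi$, with the integral over $(-\infty,t)$.

\begin{lemma}[Variance bounds]\label{lem:var}
Let $u_\ep$ have a deterministic initial value. For all $t\ge0$ and all $\xi$,
\begin{gather}
 \big\langle\|u_\ep(t)-\langle u_\ep(t)\rangle\|^2\big\rangle\lesssim\ep,\qquad
 \int_0^t\big\langle\|\nabla_\ep u_\ep\|^2\big\rangle\lesssim\|u_\ep(0)\|^2+t,\label{var1}\\
 \langle\varphi^\xi(t)\rangle=0,\qquad
 \big\langle\|\varphi^\xi(t)\|^2\big\rangle\lesssim\ep,\qquad
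 \big\langle\|\nabla_\ep\varphi^\xi(t)\|^2\big\rangle\lesssim1 .\label{var2}
\end{gather}
\end{lemma}

\begin{proof}
Note that $\delta^2\dim H_\ep\le m$. The two gradient bounds follow from It\^o's formula for $\|\cdot\|^2$ and the uniform monotonicity of $DW$.

Let $y$ be the difference of two independent copies of $u_\ep$, and let $Y=\langle\|y\|^2\rangle$. It\^o's formula gives $Y'+2\lambda\langle\|\nabla_\ep y\|^2\rangle\le4m$. By \eqref{CO} and \eqref{energy}, $\langle|(y,g)|^2\rangle\lesssim\ep^d\|g\|^2$ for each deterministic $g$. Sum this over an orthonormal basis of $P_KH$, with $K=\ep^{-1/2}$, and use \eqref{high}. Since $d\ge2$,
\[
 Y\lesssim K^d\ep^d+K^{-2}\big\langle\|\nabla_\ep y\|^2\big\rangle\le\ep+\ep\big\langle\|\nabla_\ep y\|^2\big\rangle .
\]
Hence $Y'\le C-c\,\ep^{-1}Y$. As $Y(0)=0$, we get $Y\lesssim\ep$, which proves \eqref{var1}.

This argument applies to $W(\xi+\cdot)$ with the same constants. The solution started from $0$ has zero expectation, by translation invariance. Sending the initial time to $-\infty$ proves the rest of \eqref{var2}.
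\end{proof}

For the scalar model, results of the following kind are contained in \cite{FS,AW,AD}. We give a proof that covers systems, using the couplings of \cite{FS}.

\begin{lemma}[Surface tension]\label{lem:sigma}
The limit $\sigma=\lim_{\ep\to0}\sigma_\ep$ exists, and $\sup_\xi|D\sigma_\ep(\xi)-D\sigma(\xi)|\lesssim\ep^{1/4}$. The Hessians of $\sigma_\ep$ and $\sigma$ lie between $\lambda$ and $\Lambda$, and are H\"older continuous with exponent $\theta\gamma$, uniformly in $\ep$.
\end{lemma}

\begin{proof}
By translation invariance, $D\sigma_\ep(\xi)=\langle DW(\xi+\nabla_\ep\varphi^\xi(t,x))\rangle$ for every $(t,x)$. In particular, $|D\sigma_\ep(\xi)-DW(\xi)|\lesssim1$ by \eqref{var2}.

\textbf{Step 1.} Convergence. Let $4\le N\le N'\le2N$. Let $\phi_N$ and $\phi_{N'}$ be the stationary mean-zero solutions of \eqref{micro}, with potential $W(\xi+\cdot)$, on the two tori. Identify the tori with the cubes $\{0,\dots,N-1\}^d\subset\{0,\dots,N'-1\}^d$, and use the same Brownian motions on the smaller cube. The pair is then stationary. Put
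\[
 v=\phi_N-\phi_{N'},\qquad \mathbf g=DW(\xi+\nabla\phi_N)-DW(\xi+\nabla\phi_{N'}).
\]
By \eqref{var2}, $\langle|v(x)|^2\rangle\lesssim N$ and $\langle|\mathbf g(x)|^2\rangle\lesssim1$. At the points of $\{1,\dots,N-2\}^d$ we have $dv=-\nabla^*\mathbf g\,d\tau+\sqrt2\,d\bar\beta$. Here $\bar\beta$ is the difference of the averages of $\beta$ over the two cubes, and its components have variance at most $N^{-d}$ per unit time.

Take a weight $0\le\eta\le1$ supported on these points, with $|\nabla\eta|\lesssim1/N$ and $\sum\eta\gtrsim N^d$. It\^o's formula for $\sum\eta|v|^2$ and stationarity give $\sum\langle\nabla(\eta v)\cdot\mathbf g\rangle\lesssim1$. By the product rule and monotonicity,
\[
 \sum\eta\,\langle|\nabla v|^2\rangle\lesssim1+N^{d-1}N^{1/2}.
\]
For each $x$ in the support of $\eta$,
\[
 |D\sigma_{1/N}(\xi)-D\sigma_{1/N'}(\xi)|=|\langle\mathbf g(x)\rangle|\le\Lambda\langle|\nabla v(x)|^2\rangle^{1/2}.
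\]
So this difference is $\lesssim N^{-1/4}$. Summation over dyadic scales proves the first assertion.

\textbf{Step 2.} The Hessian. Fix a unit $\zeta\in\R^{m\times d}$, and put $a^\xi=D^2W(\xi+\nabla_\ep\varphi^\xi)$. Let $\chi^\xi$ be the unique solution, bounded for $t\in\R$, of
\begin{equation}\label{corr}
 \partial_t\chi^\xi+\nabla_\ep^*a^\xi(\zeta+\nabla_\ep\chi^\xi)=0 .
\end{equation}
It is stationary, and $\|\chi^\xi(t)\|\lesssim1$ by the energy estimate. Lemma \ref{lem:meyers} gives $\|\zeta+\nabla_\ep\chi^\xi\|_{L^p(Q_1)}\lesssim1$ almost surely.

The difference quotients of $\varphi^\xi$ in the direction $\zeta$ are bounded solutions of \eqref{corr}, with $a^\xi$ replaced by an average of $D^2W$ as in \eqref{diff}. They obey the same bounds, so that $\|\nabla_\ep\varphi^\xi-\nabla_\ep\varphi^{\xi'}\|_{L^2(Q_1)}\lesssim|\xi-\xi'|$. By \eqref{c:1} and the energy estimate, they converge to $\chi^\xi$. Hence
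\begin{equation}\label{hess}
 D^2\sigma_\ep(\xi)\zeta=\Big\langle\int_{Q_1}a^\xi(\zeta+\nabla_\ep\chi^\xi)\Big\rangle .
\end{equation}
Testing \eqref{corr} with $\chi^\xi$ and using stationarity, we find
\[
 \zeta\cdot D^2\sigma_\ep(\xi)\zeta
 =\Big\langle\int_{Q_1}(\zeta+\nabla_\ep\chi^\xi)\cdot a^\xi(\zeta+\nabla_\ep\chi^\xi)\Big\rangle
 =\Big\langle\int_{Q_1}\zeta\cdot a^\xi\zeta-\nabla_\ep\chi^\xi\cdot a^\xi\nabla_\ep\chi^\xi\Big\rangle .
\]
The first expression is at least $\lambda$, and the second is at most $\Lambda$.

Finally, $\|a^\xi-a^{\xi'}\|_{L^2(Q_1)}\lesssim|\xi-\xi'|^\gamma$. H\"older's inequality gives
\[
 \|(a^\xi-a^{\xi'})(\zeta+\nabla_\ep\chi^\xi)\|_{L^2(Q_1)}\lesssim|\xi-\xi'|^{\theta\gamma}.
\]
This field is the source in the equation for $\chi^\xi-\chi^{\xi'}$. By the energy identity and stationarity, $\langle\|\nabla_\ep(\chi^\xi-\chi^{\xi'})\|_{L^2(Q_1)}^2\rangle^{1/2}$ satisfies the same bound. The H\"older estimate now follows from \eqref{hess}. All these bounds pass to $\sigma$ by the Arzel\`a--Ascoli theorem.
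\end{proof}

In particular, \eqref{diff} also holds for two solutions of \eqref{hydro}, with $\sigma$ in place of $W$. Put $\gamma_0=\theta^2\gamma$.

\begin{corollary}[Linearization]\label{cor:lin}
Let $u,u'$ be two solutions of \eqref{sde} with the same noise, or two solutions of \eqref{hydro}. Let $U,U'$ be the propagators of the linearizations along them, and let $U_b$ be as in \eqref{diff}. For $0<t-s\le T$,
\[
 \|U_b(t,s)-U(t,s)\|+\|U'(t,s)-U(t,s)\|\lesssim_T\frac{\|u'(s)-u(s)\|^{\gamma_0}}{t-s}.
\]
\end{corollary}

\begin{proof}
The left-hand side is at most $4$, so we may assume $\|u'(s)-u(s)\|\le1$. By \eqref{energy}, the norm of $\nabla_\ep(u'-u)$ in $L^2((s,t)\times\T^d)$ is $\lesssim\|u'(s)-u(s)\|$. The three coefficients therefore differ by $\lesssim_T\|u'(s)-u(s)\|^{\theta\gamma}$ in that space. Now apply \eqref{stable}.
\end{proof}

\section{Weak-norm estimates and the hydrodynamic limit}\label{sec:3}

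\noindent
\textbf{Proof of Lemma \ref{lem:weak}.}
By \eqref{compact}, for every realization of the coefficients,
\[
 \|\mathcal D\|\le\|P_K\mathcal DP_K\|+C_T(t-s)^{-1}K^{-\theta}.
\]
Let $(f_j)$ be an orthonormal basis of $P_KH$. It has $O(K^d)$ elements, and
\[
 \|P_K\mathcal DP_K\|^2\le\sum_{i,j}|(f_i,\mathcal Df_j)|^2 .
\]
Taking the expectation of each term proves the lemma. \qed

\medskip
The next proposition is a periodic, vector-valued counterpart of the quantitative hydrodynamic limit in \cite{AD}, with a smaller exponent. Its proof uses the classical monotonicity method of Minty and Tartar, with the stationary solutions $\varphi^\xi$ as oscillating test functions, and Kruzhkov's doubling of variables.

\begin{proposition}[Hydrodynamic limit]\label{prop:hydro}
Let $h\in H\cap H^1$ and $\alpha_1=1/(4d+20)$. For every solution $u_\ep$ of \eqref{sde},
\[
 \sup_{t\le T}\big\langle\|u_\ep(t)-\bar u(t)\|^2\big\rangle^{1/2}
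 \le\big\langle\|u_\ep(0)-h\|^2\big\rangle^{1/2}+C\ep^{\alpha_1},
\]
where $C$ depends in addition on $T$ and on an upper bound for $\|\nabla h\|$.
\end{proposition}

\begin{proof}
The flow is a contraction, and $\|u_\ep(0)-\Pi_\ep h\|\le\|u_\ep(0)-h\|$. We may thus assume $u_\ep(0)=\Pi_\ep h$. In this proof, constants may depend on $T$ and $\|\nabla h\|$. Put
\[
 w=\langle u_\ep\rangle,\qquad J=\langle DW(\nabla_\ep u_\ep)\rangle,\qquad\bar J=D\sigma(\nabla\bar u).
\]
Then $\partial_tw=-\nabla_\ep^*J$. By \eqref{var1}, $J$ and $\nabla_\ep w$ are bounded in $L^2(Q_T)$, and it suffices to prove $\|w(t)-\bar u(t)\|^2\lesssim\ep^{2\alpha_1}$.

\textbf{Step 1.} Regularity of $\bar u$. Spatial translates of $\bar u$ solve the same equation. Applying \eqref{diff} and \eqref{energy} to the differences gives
\begin{equation}\label{reg1}
 \sup_t\|\nabla\bar u(t)\|\le\|\nabla h\|,\qquad\|\nabla^2\bar u\|_{L^2(Q_\infty)}\lesssim1 .
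\end{equation}
Since $|\partial_t\bar u|+|\nabla\bar J|\lesssim|\nabla^2\bar u|$, we have $\|\bar u(s)-h\|\lesssim\sqrt s$. The same argument for translates in time then gives
\begin{equation}\label{reg2}
 \|\nabla\bar u(\cdot+s,\cdot+y)-\nabla\bar u\|_{L^2(Q_\infty)}\lesssim\sqrt s+|y|\qquad\text{for }s\ge0 .
\end{equation}

\textbf{Step 2.} An approximate monotonicity inequality. We claim that, for every $\xi\in\R^{m\times d}$, every $t\le T$ and every nonnegative $\eta\in C^1(\overline{Q_t})$,
\begin{equation}\label{minty}
 \int_{Q_t}\eta\,\big(J-D\sigma_\ep(\xi)\big)\cdot(\nabla_\ep w-\xi)\ge-C\|\eta\|_{C^1}\,\ep^{1/2},
\end{equation}
with $C$ independent of $\xi$. Put $v=u_\ep-\varphi^\xi$ and $\mathbf g=DW(\nabla_\ep u_\ep)-DW(\xi+\nabla_\ep\varphi^\xi)$. The noise cancels, so $\partial_tv=-\nabla_\ep^*\mathbf g$. Also $\mathbf g\cdot(\nabla_\ep v-\xi)\ge0$ pointwise. Write $\tilde v=v-\langle v\rangle$ and $\tilde{\mathbf g}=\mathbf g-\langle\mathbf g\rangle$. As $\langle v\rangle=w$ and $\langle\mathbf g\rangle=J-D\sigma_\ep(\xi)$,
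\[
 \big(J-D\sigma_\ep(\xi)\big)\cdot(\nabla_\ep w-\xi)\ge-\langle\tilde{\mathbf g}\cdot\nabla_\ep\tilde v\rangle .
\]
Testing $\partial_t\tilde v=-\nabla_\ep^*\tilde{\mathbf g}$ with $\eta\tilde v$ gives
\[
 \int_{Q_t}\eta\,\tilde{\mathbf g}\cdot\nabla_\ep\tilde v
 =-\frac12\Big[\int_{\T^d}\eta|\tilde v|^2\Big]_0^t+\frac12\int_{Q_t}\partial_t\eta\,|\tilde v|^2
 -\sum_i\int_{Q_t}\tilde{\mathbf g}_i\cdot\tilde v(\cdot+\ep e_i)\,\nabla_{\ep,i}\eta .
\]
By Lemma \ref{lem:var}, $\langle\|\tilde v(s)\|^2\rangle\lesssim\ep$ for all $s$, and $\int_0^T\langle\|\tilde{\mathbf g}\|^2\rangle\lesssim1$, uniformly in $\xi$. The claim follows from the Cauchy--Schwarz inequality.

\textbf{Step 3.} Doubling of variables. For $r\in(0,1]$, let $\eta_r\ge0$ be a smooth kernel on $\R\times\T^d$ of integral one, supported in $(0,r^2)\times\{|x|\le r\}$, with $\|\eta_r\|_{C^1}\lesssim r^{-d-4}$. For $z\in Q_{T+1}$, apply \eqref{minty} with $\xi=\nabla\bar u(z)$ and the weight $z'\mapsto\eta_r(z-z')$. Then integrate in $z$.

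By \eqref{reg2} and the Cauchy--Schwarz inequality, replacing $\nabla\bar u(z)$ by $\nabla\bar u(z')$ costs $O(r)$. By Lemma \ref{lem:sigma}, replacing $D\sigma_\ep$ by $D\sigma$ costs $O(\ep^{1/4})$. For $z'\in Q_t$ we have $\int_{Q_{T+1}}\eta_r(z-z')\,dz=1$. With $r=\ep^{2\alpha_1}$, we conclude that
\begin{equation}\label{mono}
 \int_{Q_t}(J-\bar J)\cdot(\nabla_\ep w-\nabla\bar u)\ge-C\big(r+r^{-d-4}\ep^{1/2}+\ep^{1/4}\big)\ge-C\ep^{2\alpha_1}.
\end{equation}

\textbf{Step 4.} Conclusion. Test \eqref{hydro} with $S_\ep w$ and use \eqref{smooth}. This gives
\[
 |(\partial_t\bar u,w)+(\bar J,\nabla_\ep w)|\lesssim\ep\|\nabla^2\bar u\|\,\|\nabla_\ep w\| .
\]
Since $(\partial_tw,\bar u)=-(J,\nabla_\ep\bar u)$, we also have $|(\partial_tw,\bar u)+(J,\nabla\bar u)|\lesssim\ep\|\nabla^2\bar u\|\,\|J\|$. Together with \eqref{reg1} and $\|\Pi_\ep h-h\|\lesssim\ep$, these bounds yield
\[
 \frac12\|w(t)-\bar u(t)\|^2\le-\int_{Q_t}(J-\bar J)\cdot(\nabla_\ep w-\nabla\bar u)+C\ep .
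\]
Inserting \eqref{mono} completes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:prop} and \ref{thm:fluct}}\label{sec:4}

\subsection{Proof of Theorem \ref{thm:prop}}

\noindent
\textbf{Step 1.} Arguments for \eqref{pri:prop}. Constants may depend on $T$ and $\|\nabla h\|$, and we may assume $\rho\le1$. Put
\[
 \kappa=\rho^{\alpha_1/2},\qquad K=\rho^{-\alpha_1\gamma_0/(4d)},
\]
so that $1\le K\le1/\ep$ and $\kappa K\le1$. Fix a deterministic $f\in P_KH$ with $\|f\|=1$. Let $u_\ep^\kappa$ solve \eqref{sde} on $[s,T]$, with the same noise, from $u_\ep(s)+\kappa\Pi_\ep f$. Let $\bar u^\kappa$ solve the equation in \eqref{hydro} on $[s,T]$ from $\bar u(s)+\kappa f$. By \eqref{diff} and Corollary \ref{cor:lin},
\begin{equation}\label{quot}
 \Big\|\frac{u_\ep^\kappa(t)-u_\ep(t)}\kappa-U_\ep(t,s)f\Big\|
 +\Big\|\frac{\bar u^\kappa(t)-\bar u(t)}\kappa-\bar U(t,s)f\Big\|\lesssim\frac{\kappa^{\gamma_0}}{t-s}.
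\end{equation}

By \eqref{reg1}, $\|\nabla\bar u^\kappa(s)\|\le\|\nabla h\|+2\pi$. Moreover, $\kappa\|f-\Pi_\ep f\|\lesssim\ep$. We apply Proposition \ref{prop:hydro} to $u_\ep$ from time $0$, and then to $u_\ep^\kappa$ from time $s$, to get
\[
 \big\langle\|u_\ep(t)-\bar u(t)\|^2+\|u_\ep^\kappa(t)-\bar u^\kappa(t)\|^2\big\rangle^{1/2}\lesssim\rho^{\alpha_1}.
\]
Combining this with \eqref{quot}, we obtain, for every deterministic $g$ with $\|g\|=1$,
\[
 \big\langle\big|\big(g,(U_\ep(t,s)-\bar U(t,s))f\big)\big|^2\big\rangle^{1/2}
 \lesssim\frac{\kappa^{\gamma_0}}{t-s}+\frac{\rho^{\alpha_1}}\kappa\lesssim\frac{\rho^{\alpha_1\gamma_0/2}}{t-s}.
\]
Lemma \ref{lem:weak} now gives \eqref{pri:prop}, with $\alpha=\theta\alpha_1\gamma_0/(4d)$.

\textbf{Step 2.} Arguments for \eqref{pri:weak}. Take $h'\in H\cap H^1$. Let $u_\ep'$ and $\bar u'$ be the solutions started from $\Pi_\ep h'$ and $h'$. By \eqref{diff} and \eqref{compact}, for fixed $K$ and $\ep\le1/K$, almost surely,
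\[
 \|u_\ep(s)-u_\ep'(s)\|\le\|P_K(h_\ep-\Pi_\ep h')\|+C_sK^{-\theta}\|h_\ep-\Pi_\ep h'\| .
\]
The right-hand side is deterministic. The family $h_\ep$ is bounded, and $P_Kh_\ep\to P_Kh$ strongly. Letting first $\ep\to0$ and then $K\to\infty$, we find
\[
 \limsup_{\ep\to0}\ \operatorname*{ess\,sup}\|u_\ep(s)-u_\ep'(s)\|\le\|h-h'\| .
\]
Likewise $\|\bar u(s)-\bar u'(s)\|\le\|h-h'\|$. By Proposition \ref{prop:hydro} and Step 1, \eqref{pri:weak} holds for the primed solutions. The constant in Corollary \ref{cor:lin} does not depend on $h'$. Hence the upper limit of the left-hand side of \eqref{pri:weak} is at most $C_{s,t}(\|h-h'\|^2+\|h-h'\|^{2\gamma_0})$, and we let $h'\to h$. \qed

\subsection{Proof of Theorem \ref{thm:fluct}}

\noindent
The propagator $\bar U$ is deterministic. So \eqref{CO}, the It\^o isometry and Jensen's inequality give
\[
 \big\langle|(X_\ep(t)-X(t),g)|^2\big\rangle\le2\|g\|^2\int_0^t\big\langle\|U_\ep(t,r)-\bar U(t,r)\|^2\big\rangle\,dr .
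\]
The integrand is at most $4$, and it tends to $0$ by \eqref{pri:weak}. If $h\in H^1$ and $h_\ep=\Pi_\ep h$, it is $\lesssim\min\{1,\ep^{2\alpha}(t-r)^{-2}\}$ by \eqref{pri:prop}, which gives the stated rate. Summing over Fourier modes shows that $X_\ep(t)\to X(t)$ in mean square in $H^{-\nu}$ for every $t$.

It remains to prove equicontinuity. Let $t'<t\le T$ and $g\in H\cap H^1$. Testing the adjoint equation with the difference between its solution and $\Pi_\ep g$ gives
\[
 \|U_\ep(t,t')^*g-\Pi_\ep g\|\lesssim\sqrt{t-t'}\,\|\nabla g\| .
\]
Represent $(X_\ep(t)-X_\ep(t'),g)$ by \eqref{CO}. Its integrand is bounded by $C\|g\|$ on $(t',t)$, and by $C\sqrt{t-t'}\,\|\nabla g\|$ on $(0,t')$. The Burkholder--Davis--Gundy inequality, summed over Fourier modes, yields
\[
 \big\langle\|X_\ep(t)-X_\ep(t')\|_{H^{-\nu}}^4\big\rangle\lesssim_{T,\nu}(t-t')^2\qquad\text{for }\nu>1+d/2 .
\]
The same bound holds for $X$. Kolmogorov's criterion gives equicontinuity in probability, and the theorem follows. \qed

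\section{Proof of Theorems \ref{thm:gap} and \ref{thm:cutoff}}\label{sec:5}

\noindent
Let $U^{\mathrm{eq}}$ be the propagator of $D^2W(\nabla_\ep\varphi)$, and put
\[
 Z(t,s)=\big\|U^{\mathrm{eq}}(t,s)-e^{-(t-s)\mathcal L_0}\big\| .
\]
By \eqref{var2}, Theorem \ref{thm:prop} applies to $\varphi$ with $h=0$ and $\rho\lesssim\ep^{1/2}$. By stationarity, it controls $Z(t,s)$ whenever $t-s\le2$. A longer interval can be split into pieces with lengths in $[1,2]$. Telescoping and using \eqref{energy}, we get
\begin{equation}\label{Z}
 \big\langle Z(t,s)^2\big\rangle^{1/2}\lesssim\min\Big\{1,\frac{\ep^\alpha}{t-s}\Big\}e^{-c_0(t-s)/2}\qquad\text{for all }s<t .
\end{equation}
Hence \eqref{CO}, applied to $\varphi$, shows that for $g\in H$,
\begin{equation}\label{clt}
 \Big\langle\Big|\delta^{-1}(\varphi(0),g)-\sqrt2\int_{-\infty}^0(e^{r\mathcal L_0}g,dB_r)\Big|^2\Big\rangle\lesssim\ep^\alpha\|g\|^2 .
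\end{equation}
The stochastic integral here, including the factor $\sqrt2$, is a centered Gaussian variable of variance $(g,\mathcal L_0^{-1}g)$. The representation of $\delta^{-1}(\varphi(0),g)$ in \eqref{CO} has quadratic variation at most $\|g\|^2/c_0$, so all its exponential moments are bounded uniformly in $\ep$.

The Dirichlet form of \eqref{sde} is $\delta^2\int\|DF\|^2d\mu_\ep$. The Hessian of $u\mapsto\int W(\nabla_\ep u)$ on $H_\ep$ is at least $c_0$, so the Bakry--\'Emery curvature condition holds with constant $c_0$. We use three standard consequences \cite{BGL}: the logarithmic Sobolev inequality; hypercontractivity,
\begin{equation}\label{hyper}
 \|\mathcal P_{t_*}F\|_{L^4(\mu_\ep)}\le\|F\|_{L^2(\mu_\ep)},\qquad t_*=\frac{\log3}{2c_0};
\end{equation}
and the reverse Poincar\'e inequality $2\tau\delta^2\|D\mathcal P_\tau F\|^2\le\mathcal P_\tau(F^2)$. The last one implies
\begin{equation}\label{tvreg}
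 \TV\big(\mathcal P_\tau(h,\cdot),\mathcal P_\tau(h',\cdot)\big)\le\frac{\|h-h'\|}{\delta\sqrt{2\tau}}\qquad\text{for }h,h'\in H_\ep .
\end{equation}

\subsection{Proof of Theorem \ref{thm:gap}}

\noindent
\textbf{Step 1.} The upper bound. Take a unit vector $g\in\mathcal E$ and the test function $F(u)=(u,g)$. Its Dirichlet form is at most $\delta^2$. By \eqref{clt}, its variance under $\mu_\ep$ is $\delta^2(\bar\lambda^{-1}+O(\ep^\alpha))$. Thus $\mathrm{gap}_\ep\le\bar\lambda+C\ep^\alpha$ for small $\ep$.

\textbf{Step 2.} The lower bound. By the logarithmic Sobolev inequality, the squares of a bounded family in $H^1(\mu_\ep)$ are uniformly integrable. With Rellich's theorem, this shows that $H^1(\mu_\ep)$ embeds compactly in $L^2(\mu_\ep)$. So there is a non-constant $F\in H^1(\mu_\ep)$ with $\mathcal P_tF=e^{-t\,\mathrm{gap}_\ep}F$. Differentiation with respect to the initial value gives
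\[
 D\mathcal P_tF(h)=\big\langle U_\ep(t,0)^*DF(u_\ep(t))\big\rangle,\qquad u_\ep(0)=h .
\]
This holds first for smooth compactly supported $F$, and then on $H^1(\mu_\ep)$ by density. Consequently $\Psi=\|DF\|$ satisfies
\begin{equation}\label{Psi}
 e^{-t\,\mathrm{gap}_\ep}\Psi(h)\le\big\langle\|U_\ep(t,0)\|\,\Psi(u_\ep(t))\big\rangle .
\end{equation}

We use \eqref{Psi} twice. At $t=t_*$, the bound $\|U_\ep\|\le1$, \eqref{hyper} and Step 1 give
\[
 \|\Psi\|_{L^4(\mu_\ep)}\lesssim\|\Psi\|_{L^2(\mu_\ep)} .
\]
At $t=1$, take the norm in $L^2(\mu_\ep)$ and use $\|U^{\mathrm{eq}}(1,0)\|\le e^{-\bar\lambda}+Z(1,0)$. Then
\[
 e^{-\mathrm{gap}_\ep}\|\Psi\|_{L^2(\mu_\ep)}
 \le e^{-\bar\lambda}\|\Psi\|_{L^2(\mu_\ep)}+\big\langle Z(1,0)^4\big\rangle^{1/4}\|\Psi\|_{L^4(\mu_\ep)} .
\]
Since $Z\le2$, \eqref{Z} implies $e^{-\mathrm{gap}_\ep}\le e^{-\bar\lambda}+C\ep^\alpha$. This is the required lower bound. \qed

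\subsection{Proof of Theorem \ref{thm:cutoff}}

\noindent
\textbf{Step 1.} An iteration. Let $v$ be an $H$-valued function, and put $y(t)=e^{\bar\lambda t}v(t)$. Let $t_0<\dots<t_n$ have increments in $[1,2]$, and suppose that
\begin{equation}\label{onestep}
 \big\|v(t_{j+1})-e^{-(t_{j+1}-t_j)\mathcal L_0}v(t_j)\big\|\le r_j\|v(t_j)\|\qquad\text{for }0\le j<n .
\end{equation}
The semigroup $M_t=e^{t(\bar\lambda-\mathcal L_0)}$ consists of contractions. It fixes $\mathcal E$ pointwise, and it converges to the orthogonal projection $P_{\mathcal E}$ onto $\mathcal E$ as $t\to\infty$. Induction gives $\|y(t_j)\|\le\|y(t_0)\|\prod_{i<j}(1+e^{2\bar\lambda}r_i)$. Summing the errors, we obtain
\begin{equation}\label{iter}
 \|y(t_n)-M_{t_n-t_0}y(t_0)\|\le(e^{\Sigma}-1)\|y(t_0)\|,\qquad\Sigma=e^{2\bar\lambda}\sum_jr_j .
\end{equation}

\textbf{Step 2.} Existence of $\mathcal A(h)$. Take $v=\bar u$, and apply Corollary \ref{cor:lin} to the solutions $0$ and $\bar u$. Since $\|\bar u(t)\|\le e^{-c_0t}\|h\|$, \eqref{onestep} holds with $\Sigma\le C\|h\|^{\gamma_0}e^{-c_0\gamma_0t_0}$.

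With $t_0=0$, \eqref{iter} shows that $y$ is bounded. With $t_0=L$, it then gives
\[
 \limsup_{t\to\infty}\|y(t)-P_{\mathcal E}y(L)\|\le C_he^{-c_0\gamma_0L}\qquad\text{for every }L\ge0 .
\]
So $y(t)$ converges to some $\mathcal A(h)\in\mathcal E$. Returning to $t_0=0$, we get
\[
 \|\mathcal A(h)-P_{\mathcal E}h\|\le\big(e^{C\|h\|^{\gamma_0}}-1\big)\|h\| .
\]
Thus $A_R<\infty$. Taking a small nonzero $h\in\mathcal E$ shows that $A_R>0$.

\textbf{Step 3.} The trajectory near the mixing time. Let $u_\ep(0)=h_\ep$ and $v=u_\ep-\varphi$. We claim that, for every $s\in\R$,
\begin{equation}\label{signal}
 \delta^{-1}v(t_\ep+s)\to e^{-\bar\lambda s}\mathcal A(h)\qquad\text{in probability in }H .
\end{equation}
Fix $L\ge1$. For small $\ep$, choose a deterministic partition as in Step 1, with $t_0=L$ and $t_n=t_\ep+s$. By \eqref{diff} and Corollary \ref{cor:lin}, \eqref{onestep} holds with
\[
 r_j=C\big(e^{-c_0t_j}\|v(0)\|\big)^{\gamma_0}+Z(t_{j+1},t_j).
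\]
At this point the operator norm is essential, because $v(t_j)$ is random. There are $O(\log(1/\ep))$ steps, so $\sum_jZ(t_{j+1},t_j)\to0$ in probability by \eqref{Z}. The family $h_\ep$ is bounded, and $\varphi(0)\to0$ in probability. Hence, with probability tending to one, $\Sigma\le C'e^{-c_0\gamma_0L}$, where $C'$ is independent of $L$ and $\ep$.

By \eqref{pri:weak} and \eqref{var2}, $y(L)\to e^{\bar\lambda L}\bar u(L)$ in probability. Since $M_t$ is a contraction that fixes $\mathcal A(h)$, \eqref{iter} gives
\[
 \|y(t_\ep+s)-\mathcal A(h)\|\le\|y(L)-\mathcal A(h)\|+(e^\Sigma-1)\|y(L)\| .
\]
Let $\ep\to0$ and then $L\to\infty$. By Step 2, $y(t_\ep+s)\to\mathcal A(h)$ in probability. This is \eqref{signal}, because $e^{-\bar\lambda t_\ep}=\delta$.

\textbf{Step 4.} Tilted measures. For $f\in\mathcal E$, let $\mu_{\ep,f}$ be the probability measure proportional to $e^{(f,u)/\delta}\mu_\ep(du)$. It is invariant for \eqref{sde} with the additional drift $\delta\Pi_\ep f$. Let $\varphi_f$ be the stationary solution of that equation, driven by the same noise. We claim that
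\begin{gather}
 \delta^{-1}\big(\varphi_f(0)-\varphi(0)\big)\to\bar\lambda^{-1}f\qquad\text{in probability in }H,\label{t1}\\
 \TV(\mu_{\ep,f}\mathcal P_\tau,\mu_{\ep,f})\le\sqrt{\tau/8}\,\|f\|,\label{t2}\\
 \TV(\mu_{\ep,f},\mu_\ep)\to\erf\Big(\|f\|\big/\sqrt{8\bar\lambda}\Big).\label{t3}
\end{gather}

The difference $w=\varphi_f-\varphi$ is a bounded solution of $\partial_tw+\nabla_\ep^*b\nabla_\ep w=\delta\Pi_\ep f$, with $b$ as in \eqref{diff}. Therefore
\[
 \delta^{-1}w(0)=\int_0^\infty U_b(0,-t)f\,dt .
\]
The energy estimate gives $\int_{-t}^0\|\nabla_\ep w\|^2\lesssim(1+t)\delta^2\|f\|^2$. For each fixed $t>0$, \eqref{c:1} and \eqref{stable} then show that $\|U_b(0,-t)-U^{\mathrm{eq}}(0,-t)\|\to0$, uniformly in the realization. By \eqref{Z}, \eqref{energy} and dominated convergence, $\delta^{-1}w(0)$ converges in mean square to $\mathcal L_0^{-1}f=\bar\lambda^{-1}f$. This proves \eqref{t1}.

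Next, start the forced and the unforced dynamics from $\mu_{\ep,f}$. By Girsanov's theorem, the relative entropy of their laws on $[0,\tau]$ is at most $\tau\|f\|^2/4$. Pinsker's inequality gives \eqref{t2}.

Finally, put $Y_\ep=\delta^{-1}(\varphi(0),f)$, so that
\[
 \TV(\mu_{\ep,f},\mu_\ep)=\frac12\Big\langle\Big|\frac{e^{Y_\ep}}{\langle e^{Y_\ep}\rangle}-1\Big|\Big\rangle .
\]
By \eqref{clt}, $Y_\ep$ converges in law to a centered Gaussian variable $Y$ of variance $\varsigma^2=\|f\|^2/\bar\lambda$. Its exponential moments are uniformly bounded. The distance therefore tends to $\frac12\langle|e^{Y-\varsigma^2/2}-1|\rangle=\erf(\varsigma/\sqrt8)$, which is \eqref{t3}.

\textbf{Step 5.} Arguments for \eqref{pri:profile}. Fix $\tau\in(0,1)$, and set
\[
 t'=t_\ep+s-\tau,\qquad f=\bar\lambda e^{-\bar\lambda(s-\tau)}\mathcal A(h).
\]
By \eqref{signal}, \eqref{t1} and the stationarity of the pair $(\varphi_f,\varphi)$, we have $\delta^{-1}\|u_\ep(t')-\varphi_f(t')\|\to0$ in probability. The Markov property and \eqref{tvreg} give
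\[
 \TV\big(\mathcal P_{t_\ep+s}(h_\ep,\cdot),\mu_{\ep,f}\mathcal P_\tau\big)
 \le\bigg\langle\min\Big\{1,\frac{\|u_\ep(t')-\varphi_f(t')\|}{\delta\sqrt{2\tau}}\Big\}\bigg\rangle\to0 .
\]
Together with \eqref{t2} and \eqref{t3}, this yields
\[
 \limsup_{\ep\to0}\Big|\TV\big(\mathcal P_{t_\ep+s}(h_\ep,\cdot),\mu_\ep\big)
 -\erf\Big(\sqrt{\bar\lambda/8}\,\|\mathcal A(h)\|e^{-\bar\lambda(s-\tau)}\Big)\Big|\le\sqrt{\tau/8}\,\|f\| .
\]
Letting $\tau\to0$ proves \eqref{pri:profile}.

\textbf{Step 6.} Arguments for \eqref{pri:worst}. Apply \eqref{pri:profile} to $h_\ep=\Pi_\ep h$, and take the supremum over $\|h\|\le R$. This gives the lower bound. For the upper bound, choose a sequence $\ep\to0$ and points $h_\ep$ with $\|h_\ep\|\le R$ along which the upper limit in \eqref{pri:worst} is attained. A subsequence converges weakly to some $h$ with $\|h\|\le R$. The proof of \eqref{pri:profile} applies along this subsequence, and $\|\mathcal A(h)\|\le A_R$. \qed

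\end{document}
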